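\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\rmap}{\longrightarrow}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ft}{\mathfrak{t}}

\begin{document}
\title[Poisson manifolds of strong compact type]{On the existence of Poisson manifolds of strong compact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By constructing explicit compact symplectic realizations, we show that every compact integral affine orbifold is the leaf space of a Poisson manifold with compact Weinstein groupoid. We also show that such a Poisson manifold need not have a compact realization of minimal dimension.
\end{abstract}
\maketitle

\section*{Introduction}

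A \textbf{symplectic realization} of a Poisson manifold $(M,\pi)$ is a surjective Poisson submersion
\[ \mu:(S,\omega)\rmap (M,\pi)\]
defined on a symplectic manifold. Realizations always exist. Crainic and M\u{a}rcu\c{t} \cite{CM} obtain one by averaging the canonical form of $T^*M$ along the flow of a spray. Their $S$ is a neighborhood of the zero-section. When $(M,\pi)$ is integrable, it models a neighborhood of the units in the Weinstein groupoid $\Sigma(M,\pi)$, the symplectic groupoid with simply connected source fibers \cite{CF}. This paper is about the case in which that local realization closes up to a compact one.

\begin{definition}
A connected Poisson manifold is of \textbf{strong compact type} if $\Sigma(M,\pi)$ is a compact Hausdorff Lie groupoid. It is of \textbf{strong s-proper type} if $\Sigma(M,\pi)$ is a Hausdorff Lie groupoid with proper source map.
\end{definition}

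These notions are due to Crainic, Fernandes and Mart\'inez Torres \cite{PMCT1}. The first is the Poisson counterpart of a compact semisimple Lie algebra, and it has an extensive structure theory. A Poisson manifold of strong compact type is regular \cite{PMCT3}, and its space of symplectic leaves is a compact integral affine orbifold \cite{PMCT2}. The basic existence problem of the theory is to decide which orbifolds arise in this way.

Very few were known to arise. The first non-symplectic example, with leaf space a circle, was found by Mart\'inez Torres \cite{MT}, building on Kotschick \cite{Kot}. Zwaan \cite{Zw} then realized the strongly integral affine $2$-tori. Both constructions use the period map of K3 surfaces, so the rank of the K3 lattice bounds the dimension of the leaf spaces that they can reach. To my knowledge, all other known examples are derived from these by operations such as products. Our main result solves the problem in general.

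\begin{theorem}\label{main}
Every compact connected integral affine orbifold $B$ is the leaf space, with its integral affine structure, of a Poisson manifold $(M,\pi)$ of strong compact type. Moreover, $(M,\pi)$ can be chosen to have a compact symplectic realization of dimension $\dim M+\dim B$.
\end{theorem}

Orbifolds are understood to be effective. No completeness or rationality assumption is made on $B$.

\begin{example}\rm
For $B=\R/\Z$ the construction starts from the symplectic forms
\[ \omega_b=\sum_{i=1}^3 dy_i\wedge dx_i+2(dx_1+b\,dx_2)\wedge dx_3,\qquad b\in\R,\]
on $\R^6/\Z^6$. The substitution $x_1\mapsto x_1+x_2$, $y_2\mapsto y_2-y_1$ turns $\omega_b$ into $\omega_{b+1}$, so these tori form a bundle over $B$. One obtains $M$ by dividing each torus by $\pm1$ and resolving its $64$ singular points.
\end{example}

For non-compact leaf spaces there is exactly one obstruction. To state it, recall that a connected integral affine orbifold is developable \cite[Chapter 13]{Th}:
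\[ B=N/\Gamma,\]
where $N$ is a simply connected integral affine manifold and $\Gamma$ is a discrete group acting properly and effectively by automorphisms. The integral affine structure of $N$ is a group $\Lambda\cong\Z^q$ of closed $1$-forms which gives a lattice in every cotangent space. We say that $B$ has \textbf{finitely generated periods} if there is a finitely generated, $\Gamma$-invariant subgroup
\begin{equation}\label{H}
H\subset C^\infty(N)\quad\textrm{with}\quad dH=\Lambda .
\end{equation}

\begin{theorem}\label{sproper}
A connected integral affine orbifold is the leaf space of a regular Poisson manifold of strong s-proper type if and only if it has finitely generated periods.
\end{theorem}

The realizations in Theorem \ref{main} have the least possible dimension, because the Hamiltonian vector fields of local Casimirs are tangent to the fibers of any realization. A second use of the construction shows that compactness of $\Sigma(M,\pi)$ does not guarantee such realizations.

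\begin{theorem}\label{nominimal}
There is a Poisson manifold $M$ of strong compact type, with simply connected leaves and with a $3$-torus as leaf space, which has no compact symplectic realization of dimension $\dim M+3$.
\end{theorem}

The difficulty in Theorem \ref{main} is that two requirements work against each other. The cohomology class of the leaves must vary linearly and return to itself under an infinite group. This is easy to arrange on tori, as in McDuff's work on circle actions \cite{McD}. But the leaves must also have finite fundamental group. We first build a realization out of Heisenberg nilmanifolds, and then kill the fundamental group by dividing by an involution and resolving. The last step is Kummer's construction. It was applied to a symplectic nilmanifold by Fern\'andez and Mu\~noz \cite{FM}, and Kummer surfaces occur as reduced spaces in Tolman's work \cite{Tol}. The point here is that it can be done equivariantly for an arbitrary integral affine holonomy, while keeping the torus action free.

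The first step of the proof is to check that a compact $B$ has finitely generated periods. In this case $\Gamma$ has a finite generating set, which we take closed under inverses. Choose functions $h_1,\ldots,h_q$ whose differentials form a basis of $\Lambda$. For each generator $\gamma$,
\[ h_i\circ\gamma=\sum_j A_{ij}(\gamma)h_j+c_i(\gamma),\qquad A_{ij}(\gamma)\in\Z,\ c_i(\gamma)\in\R .\]
The group generated by the $h_i$ and the finitely many constants $c_i(\gamma)$ satisfies (\ref{H}). This group is the only input of the construction. From now on we assume $q\geq1$, the case of a point being trivial.

\section{Realizations and groupoids}\label{sec-groupoids}

We recall how the leaf space gets its structure. Let $(M,\pi)$ be regular and integrable, and let $\nu_x^*$ be the conormal space at $x$ to the symplectic leaf. It is the isotropy Lie algebra of $\Sigma(M,\pi)$ at $x$, and it is abelian. The kernel $\mathcal N_x\subset\nu_x^*$ of its exponential map is the \textbf{monodromy group}. In the strong s-proper case these groups are lattices, and they define the integral affine structure of the leaf space \cite{PMCT2}. We use the following two known facts \cite{CF,PMCT2}, neither of which is needed for Theorem \ref{main}.

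\begin{enumerate}
\item[(M1)] $\mathcal N_x$ consists of the transverse derivatives of the symplectic areas of the $2$-spheres in the leaf through $x$. This description defines $\mathcal N_x$ for every regular Poisson manifold.
\item[(M2)] Suppose that $M$ is compact and connected, that its leaves are simply connected and are the fibers of a submersion $M\rmap B$, and that $\mathcal N$ is the pull-back of an integral affine structure on $B$. Then $M$ is of strong compact type: $\Sigma(M,\pi)$ is smooth, and it is a torus bundle over $M\times_BM$.
\end{enumerate}

\vspace*{.1in}
Let $B=N/\Gamma$ be as in the introduction, and put
\[ \ft=\Lambda\otimes\R,\qquad T=\ft/\Lambda .\]
We view $\ft$ as a space of closed $1$-forms on $N$, so that $T^*N=N\times\ft$. By a \textbf{$T$-space over $N$} we mean a symplectic manifold $(P,\omega)$ with a free action of $T$ and a $T$-invariant proper map $J:P\rmap N$ such that
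\begin{equation}\label{moment}
i_{\lambda_P}\omega=J^*\lambda\qquad\textrm{for all }\lambda\in\ft .
\end{equation}
Since the action is free, $J$ is a submersion. We call $P$ \textbf{equivariant} if $\Gamma$ acts on it by symplectomorphisms and $J$ is equivariant. By (\ref{moment}), $\Gamma$ then normalizes the action of $T$.

The next lemma reduces our problem to finding one such space. It rests on the standard gauge groupoid construction (see e.g. \cite{PMCT1,PMCT2}).

\begin{lemma}\label{gauge}
Assume that there is an equivariant $T$-space over $N$ with simply connected fibers. Then $B$ is the leaf space of a regular Poisson manifold $M$ of strong s-proper type, which has a proper symplectic realization of dimension $\dim M+q$. If $B$ is compact, then so are $M$, its Weinstein groupoid and the realization.
\end{lemma}

\begin{proof}
We first arrange that $\Gamma$ acts freely on $P/T$. Each stabilizer $\Gamma_b$ is finite. It acts faithfully on $\Lambda$, since an affine automorphism of $N$ is determined by its $1$-jet at a point. By Minkowski's lemma it therefore injects into the finite group $G=GL(\Lambda/3\Lambda)$. By a theorem of Serre \cite{Se}, every finite group acts freely on some simply connected smooth complex projective variety. Let $Y$ be such a variety for $G$, with an invariant K\"ahler form, and replace $P$ by $P\times Y$ with the diagonal action of $\Gamma$. (When $B$ is a manifold this step is not needed.)

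The quotient $P/T$ is a Poisson manifold whose leaves are the reduced spaces $J^{-1}(b)/T$. By (\ref{moment}), the submanifold $P\times_NP$ of $P\times\overline P$ is coisotropic, and its characteristic leaves are the diagonal $T$-orbits. Hence
\[ \widetilde{\mathcal G}=(P\times_NP)/T\rightrightarrows P/T \]
is a Lie groupoid with a multiplicative symplectic form $\Omega$, induced by $\mathrm{pr}_1^*\omega-\mathrm{pr}_2^*\omega$. Its target map is Poisson, since reduction preserves the brackets of invariant functions. Its source map is proper, with fibers $J^{-1}(b)$.

The group $\Gamma$ acts on this symplectic groupoid by automorphisms, freely and properly on its base. So $\mathcal G=\widetilde{\mathcal G}/\Gamma$ is a Hausdorff symplectic groupoid over
\[ M=(P/T)/\Gamma,\]
with proper source map and with the same source fibers. These are simply connected, hence $\mathcal G=\Sigma(M,\pi)$.

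The symplectic foliation of $M$ is the quotient by $\Gamma$ of the foliation by the fibers of $P/T\rmap N$. Its leaf orbifold is therefore $N/\Gamma$. By (\ref{moment}), $\Omega$ identifies the conormal vector $\lambda\in\ft$ with the right-invariant vector field induced by $(\lambda_P,0)$. As $T$ acts freely on $P$ and $\Gamma$ acts freely on $P/T$, the kernel of the exponential map is exactly $\Lambda$. So the induced integral affine structure is the given one.

Finally, $S=P/\Gamma\rmap M$ is a Poisson submersion with fibers $T$. The last assertion of the lemma follows from the properness of $J$.
\end{proof}

\section{A group generated by involutions}

Assume that $B$ has finitely generated periods, and fix $H$ as in (\ref{H}). Consider the lattice and the vector space
\[ L=H\oplus\Z,\qquad V=L\otimes_\Z\R,\qquad n=\dim V\geq2,\]
and the dual lattice $L^*\subset V^*$. Note that $V$ is the abstract tensor product: rationally independent constants in $H$ give independent vectors. This is what allows irrational translations in the holonomy. The group $\Gamma$ acts on $L$ by $\gamma(h,m)=(h\circ\gamma^{-1},m)$. The skew-symmetric pairing
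\[ \beta\big((h,m),(h',m')\big)=m'h-mh' \]
extends to a bilinear map $\beta:V\times V\rmap C^\infty(N)$. We write $\beta_b(x,x')\in\R$ for its value at $b\in N$, and $\dot\beta(x,x')\in\ft$ for its differential. Then
\begin{equation}\label{beta}
\beta_{\gamma b}(\gamma x,\gamma x')=\beta_b(x,x'),\qquad \dot\beta(L,L)=\Lambda .
\end{equation}

We work on the cotangent bundle
\[ X=T^*(N\times V)=N\times\ft\times V\times V^*,\]
with points $(b,\tau,x,y)$. Its symplectic form is the differential of the tautological $1$-form. For $\lambda\in\ft$, $\eta\in V^*$ and $\ell\in V$ define
\begin{align*}
z_\lambda(b,\tau,x,y)&=(b,\tau+\lambda,x,y),\\
u_\eta(b,\tau,x,y)&=(b,\tau,x,y+\eta),\\
a_\ell(b,\tau,x,y)&=\big(b,\ \tau+\dot\beta(\ell,x),\ x+\ell,\ y+\beta_b(\ell,\cdot)\big),\\
\iota(b,\tau,x,y)&=(b,\tau,-x,-y).
\end{align*}
All of these are symplectic. The first two are fiberwise translations by closed $1$-forms, and $\iota$ is a cotangent lift. The map $a_\ell$ is the fiberwise translation by the differential of $(b,x)\mapsto\beta_b(\ell,x)$, followed by the cotangent lift of $x\mapsto x+\ell$. The action $z$ of $\ft$ satisfies (\ref{moment}) for the projection to $N$.

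The maps $z_\lambda$ commute with all the others, $u_\eta$ commutes with $a_\ell$, and
\begin{equation}\label{relations}
a_\ell\, a_{\ell'}=z_{\dot\beta(\ell,\ell')}\,a_{\ell+\ell'},\qquad \iota\, a_\ell\,\iota=a_{-\ell},\qquad \iota\, u_\eta\,\iota=u_{-\eta}.
\end{equation}
By (\ref{beta}) it follows that
\[ \Pi=\{z_\lambda u_\eta a_\ell\,\iota^e:\ \lambda\in\Lambda,\ \eta\in L^*,\ \ell\in L,\ e\in\{0,1\}\} \]
is a group. We let $\Gamma$ act on $X$ by the cotangent lift of its diagonal action on $N\times V$. Then $\gamma$ commutes with $\iota$, and it conjugates $z_\lambda$, $u_\eta$, $a_\ell$ to $z_{\gamma\lambda}$, $u_{\gamma\eta}$, $a_{\gamma\ell}$. So $\Gamma$ normalizes $\Pi$.

For $\ell\in L$ and $\eta\in L^*$, the group $\Pi$ contains the involution
\begin{equation}\label{conj}
r_{\ell,\eta}=u_\eta a_\ell\,\iota=(u_{\eta/2}a_{\ell/2})\,\iota\,(u_{\eta/2}a_{\ell/2})^{-1}.
\end{equation}
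Its fixed point set is
\[ Z_{\ell,\eta}=\big\{x=\tfrac12\ell,\ \ y=\tfrac12\eta+\tfrac12\beta_b(\ell,\cdot)\big\}.\]
There is no condition on $\tau$ here, because $\dot\beta(\ell,\ell)=0$. We denote by $Z$ the union of these sets.

\begin{lemma}\label{group}
The group $\Pi$ acts properly on $X$, freely outside $Z$, and $X/\Pi\rmap N$ is proper. Moreover, $\Pi$ is generated by the involutions $r_{\ell,\eta}$.
\end{lemma}

\begin{proof}
Suppose that $z_\lambda u_\eta a_\ell\iota^e$ maps some point of a given compact set into that set. The $x$-component bounds $\ell$, and then the components $y$ and $\tau$ bound $\eta$ and $\lambda$. So the action is proper. In the same order, one can use $\Pi$ to move $x$, $y$ and $\tau$ into fixed compact fundamental domains of $L$, $L^*$ and $\Lambda$. So $X/\Pi\rmap N$ is proper.

If $z_\lambda u_\eta a_\ell$ fixes the components $(x,y)$ of a point, then $\ell=0$ and $\eta=0$. If $z_\lambda r_{\ell,\eta}$ fixes them, then the point lies in $Z_{\ell,\eta}$. Hence the action is free outside $Z$.

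The subgroup generated by the involutions contains $\iota=r_{0,0}$, hence all $a_\ell=r_{\ell,0}\,\iota$ and all $u_\eta=r_{0,\eta}\,\iota$. For $\ell=(h,0)$ and $\ell'=(0,1)$, the relations (\ref{relations}) give
\[ a_\ell\,a_{\ell'}\,a_{\ell+\ell'}^{-1}=z_{dh}.\]
Since $dH=\Lambda$, that subgroup is all of $\Pi$.
\end{proof}

Thus $X^\circ=(X\setminus Z)/\Pi$ is a symplectic manifold on which $T$ and $\Gamma$ act. The second paragraph of the proof also shows that $T$ acts freely on it.

To fill in the ends of $X^\circ$ we need circle actions around $Z$. In general $\Gamma$ preserves no inner product on $V$, so we let the inner product depend on $b$.

\begin{lemma}\label{metric}
There exist $\delta>0$ and a smooth $\Gamma$-equivariant family of inner products on $V$, parametrized by $N$, for which all non-zero vectors of $L$ and of $L^*$ have length at least $\delta$.
\end{lemma}

\begin{proof}
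Equivariant families exist because the action on $N$ is proper. When $B$ is compact, any of them will do.

In general we use the well-rounded retraction \cite{Ash}. This is a continuous $GL(L)$-equivariant map which replaces an inner product by one whose shortest non-zero lattice vectors have length $1$ and span $V$. A non-zero element of $L^*$ takes a non-zero integer value on one of these vectors, so its length is also at least $1$. Apply the retraction to an equivariant family. Using an invariant partition of unity, approximate the result by a smooth equivariant family, changing lengths by a factor of at most $2$. Then $\delta=1/2$ works.
\end{proof}

Using these norms, define
\[ K_{\ell,\eta}=\big|x-\tfrac12\ell\big|_b^2+\big|y-\tfrac12\eta-\tfrac12\beta_b(\ell,\cdot)\big|_b^2,\qquad W_{\ell,\eta}=\{K_{\ell,\eta}<\delta^2/25\}.\]
For fixed $b$, the sets $W_{\ell,\eta}$ are products of $\ft$ with balls of radius $\delta/5$ in $V\times V^*$, and the centers of these balls are at least $\delta/2$ apart. So the $W_{\ell,\eta}$ form a locally finite family with disjoint closures.

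The functions $K_{\ell,\eta}$ do not depend on $\tau$. They are permuted by $a_{\ell'}$, $u_{\eta'}$, $\iota$ and $\gamma$, which send the index $(\ell,\eta)$ to
\begin{equation}\label{indices}
(\ell+2\ell',\eta),\qquad(\ell,\eta+2\eta'),\qquad(-\ell,-\eta),\qquad(\gamma\ell,\gamma\eta),
\end{equation}
respectively. Hence they define a single function $K$ on the image $W^\circ\subset X^\circ$ of $\bigcup W_{\ell,\eta}\setminus Z$, and $K$ is invariant under $T$ and $\Gamma$.

\begin{lemma}\label{circle}
The Hamiltonian flow of $K$ defines an action of a circle $C$ on $W^\circ$, which preserves $b$ and commutes with $T$ and $\Gamma$. The action of $T\times C$ is free. A $C$-orbit, traversed once, lifts to a path in some $W_{\ell,\eta}$ from a point $\xi$ to $r_{\ell,\eta}(\xi)$.
\end{lemma}

\begin{proof}
Consider first $K_{0,0}=|x|_b^2+|y|_b^2$. An orthonormal frame over an open set $U\subset N$ gives a diffeomorphism $U\times V\cong U\times\R^n$. Its cotangent lift is a symplectomorphism onto $T^*U\times T^*\R^n$. It turns $K_{0,0}$ into the standard quadratic function on the second factor, and $\iota$ into $-1$ on that factor. So the flow preserves $b$ and is periodic, and after half a period it equals $\iota$. At times which are not multiples of the half period, it moves every $(x,y)\neq0$ to a point different from $\pm(x,y)$.

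By (\ref{conj}), the corresponding statements hold for $K_{\ell,\eta}$ and $r_{\ell,\eta}$. Let $C$ be the group of times modulo the half period. It acts on $W^\circ$, and it commutes with $T$ and $\Gamma$ because these preserve $K$ and the symplectic form.

It remains to check freeness. Write $\psi_s$ for the flow, and suppose that $z_t\psi_s(\xi)=g(\xi)$ with $t\in\ft$, $g\in\Pi$ and $\xi\in W_{\ell,\eta}\setminus Z$. Then $g$ preserves $W_{\ell,\eta}$. By (\ref{indices}), $g$ is $z_\lambda$ or $z_\lambda r_{\ell,\eta}$. Comparing the components $(x,y)$ shows that $s$ is trivial in $C$. Since $T$ acts freely on $X^\circ$, it follows that $t\in\Lambda$.
\end{proof}

\section{The proof of the main theorem}

We can now produce the space required by Lemma \ref{gauge}. The statement about fixed points will be used in the next section.

\begin{lemma}\label{space}
If $B$ has finitely generated periods, there is an equivariant $T$-space $P$ over $N$ with simply connected fibers. For each $b\in N$, the stabilizer $\Gamma_b$ has a fixed point in $J^{-1}(b)$.
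\end{lemma}

\begin{proof}
Let $\epsilon=\delta^2/50$, and let $P$ be the symplectic cut \cite{Ler} of $X^\circ$ along $K=\epsilon$. That is, we remove $\{K<\epsilon\}$ and collapse the $C$-orbits in $\{K=\epsilon\}$ to points. Since $C$ acts freely, $P$ is a symplectic manifold. It contains
\[ E=\{K=\epsilon\}/C\]
as a submanifold of codimension two, and $P\setminus E$ is the open subset $X^\circ\setminus\{K\leq\epsilon\}$ of $X^\circ$. Near $E$, it is a symplectic quotient of $W^\circ\times\mathbb C$ by $C$. In particular, a neighborhood of $E$ is a disc bundle whose boundary circles are $C$-orbits.

By Lemma \ref{circle}, the projection to $N$ descends to a smooth map $J:P\rmap N$, and the actions of $T$ and $\Gamma$ descend to smooth actions on $P$. The action of $T$ is free, since $T\times C$ acts freely on $W^\circ$. Equation (\ref{moment}) and the invariance of the symplectic form hold on the dense set $P\setminus E$, hence everywhere. The map $J$ is proper by Lemma \ref{group}, because $P$ is a quotient of a closed subset of $X/\Pi$.

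Consider a fiber $P_b=J^{-1}(b)$. We have
\[ P_b\setminus E=\big(\ft\times(V\times V^*\setminus\mathcal B)\big)/\Pi,\]
where $\mathcal B$ is a locally finite union of disjoint closed balls. As $2n\geq4$, the space in parentheses is simply connected, so $\pi_1(P_b\setminus E)=\Pi$. The set $E\cap P_b$ has codimension two in $P_b$. Hence $P_b$ is connected and
\[ \Pi\rmap\pi_1(P_b)\]
is surjective. The $C$-orbits near $E$ bound discs in $P_b$. By Lemma \ref{circle} they represent the conjugacy classes of all the $r_{\ell,\eta}$. These involutions generate $\Pi$, so $P_b$ is simply connected.

Finally, $\Gamma$ fixes the vector $v=(0,1)\in L$. Therefore $\Gamma_b$ fixes the points $(b,0,tv,0)\in X$. For $\epsilon<|tv|_b^2<2\epsilon$ they define points of $P_b$.
\end{proof}

A compact $B$ has finitely generated periods, as we saw in the introduction. So Lemmas \ref{gauge} and \ref{space} prove Theorem \ref{main}, as well as the ``if'' part of Theorem \ref{sproper}.

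\vspace*{.1in}
For the ``only if'' part, let $M$ be regular and of strong s-proper type, with leaf space $N/\Gamma$. Pulling back the orbifold covering $N\rmap B$, we obtain a $\Gamma$-covering of $M$ with an equivariant proper submersion onto $N$. Its fibers $(F_b,\omega_b)$ are finite coverings of the leaves. Since $N$ is simply connected, the groups $H_2(F_b;\Z)$ are canonically identified with one another. Let $H$ be the group of functions
\[ b\longmapsto\int_\alpha\omega_b,\]
where $\alpha$ runs over the spherical classes. It is $\Gamma$-invariant, and it is finitely generated because $F_b$ is compact. By (M1), $dH=\Lambda$. This completes the proof of Theorem \ref{sproper}.

\section{An example without minimal realizations}

Here we prove Theorem \ref{nominimal}. The main task is to find a Poisson manifold of strong compact type over $\R^3/\Z^3$ on which the pull-back of
\[ \mathrm{vol}=db_1\wedge db_2\wedge db_3\]
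is exact. We obtain it by applying Lemma \ref{space} to an orbifold which fibers over $\R^3/\Z^3$.

Consider $\R^7$, with coordinates $(b_1,b_2,b_3,s,w_1,w_2,w_3)$ and the standard integral affine structure. Let $\Gamma_0$ be the group of maps
\[ (b,s,w)\longmapsto\big(b+k,\ s+c-k_1b_2+l_1w_2,\ w_1+l_1,\ w_2+l_2,\ w_3+l_3-l_2b_3\big),\]
with $k,l\in\Z^3$ and $c\in\Z$. It acts freely, properly and cocompactly. It preserves the forms $db_i$, $dw_1$, $dw_2$ and
\[ \vartheta=ds+b_1db_2-w_1dw_2,\qquad \zeta=dw_3+w_2db_3.\]
The involution $j:w\mapsto-w$ normalizes $\Gamma_0$. Let $\Gamma=\Gamma_0\rtimes\langle j\rangle$. We have
\begin{equation}\label{exact}
\mathrm{vol}=d(\vartheta\wedge db_3-dw_1\wedge\zeta),
\end{equation}
and the $2$-form in parentheses is $\Gamma$-invariant.

Let $\Delta\subset\Gamma$ be the subgroup which fixes $b$. Let $g_i\in\Gamma_0$ be the element with $l_i=1$ and all other parameters zero. The commutator of $g_1$ and $g_2$ is a unit translation in $s$, and $jg_ij=g_i^{-1}$. So $\Delta$ is generated by the involutions $j$, $g_1j$, $g_2j$, $g_3j$. Being affine involutions, they have fixed points in each fiber $\{b\}\times\R^4$.

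\vspace*{.1in}
Let $J:P\rmap\R^7$ be the space given by Lemma \ref{space}. Let $T^3\subset T$ be the subtorus generated by $db_1,db_2,db_3$; it commutes with $\Gamma$. Then
\[ M_0=P/(T^3\times\Gamma_0)\rmap\R^3/\Z^3\]
is a bundle of closed symplectic manifolds. The fiber over $b$ is the quotient by $\Delta\cap\Gamma_0$ of
\[ \widetilde F_b=J^{-1}(\{b\}\times\R^4)/T^3.\]
The manifold $J^{-1}(\{b\}\times\R^4)$ is simply connected. Hence so is $\widetilde F_b$, and the Chern class
\begin{equation}\label{chern}
\pi_2(\widetilde F_b)\rmap\pi_1(T^3)=\Z^3
\end{equation}
is surjective.

The involution $j$ acts symplectically on each fiber of $M_0$. Its fixed point set $Z_0$ is a bundle of symplectic submanifolds. Their codimension is even, and it is at least $3$ because $j$ reverses the three coordinates $w_i$. So it is at least $4$.

We apply the equivariant symplectic neighborhood theorem with parameters. It provides, near $Z_0$, a fiberwise Hamiltonian circle action which fixes $Z_0$, has all normal weights equal to one, and contains $j$. Normalize its Hamiltonian to vanish on $Z_0$. As in Lemma \ref{space}, cut the fibers of $(M_0\setminus Z_0)/j$ at a small level, independent of $b$. The result is a compact Poisson manifold
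\[ p:M\rmap\R^3/\Z^3\]
whose leaves $F_b$ are the fibers of $p$. Let $E_b\subset F_b$ be the divisor created by the cut. Each of its components is a bundle of projective spaces.

\begin{lemma}\label{second}
The leaves of $M$ are simply connected, its monodromy groups form a constant lattice in $\Q\,db_1+\Q\,db_2+\Q\,db_3$, and $p^*\mathrm{vol}$ is exact.
\end{lemma}

\begin{proof}
The manifold $F_b\setminus E_b$ is obtained from $\widetilde F_b$ by removing tubes around submanifolds of codimension at least $4$ and dividing by $\Delta$. So its fundamental group is $\Delta$. By the last assertion of Lemma \ref{space}, each of the four generating involutions has a fixed point in $\widetilde F_b$. As in the proof of that lemma, these involutions become trivial in $\pi_1(F_b)$. Hence $F_b$ is simply connected.

Consider the exact sequence
\[ H_2(F_b\setminus E_b;\Q)\rmap H_2(F_b;\Q)\rmap H_0(E_b;\Q).\]
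A projective line in a component of $E_b$ has intersection number $-2$ with that component. So $H_2(F_b;\Q)$ is spanned by such lines and by classes in $F_b\setminus E_b$. The areas of the lines do not depend on $b$. A class in $F_b\setminus E_b$ lifts rationally to the double covering, which is an open subset of a fiber of $M_0$. By the Duistermaat--Heckman theorem \cite{DH}, the differential of its area is a constant rational covector, given by the Chern class of the $T^3$-bundle.

By (M1), the monodromy groups therefore form a constant, finitely generated group of rational covectors. This group has rank $3$, since (\ref{chern}) is surjective and spheres in $\widetilde F_b$ can be pushed off the tubes.

Finally, collapsing the projective spaces gives a continuous map $M\rmap M_0/j$ over $\R^3/\Z^3$. So $p$ factors through $\R^7/\Gamma$. The real cohomology of this orbifold is computed by $\Gamma$-invariant forms, and the class of $\mathrm{vol}$ vanishes there by (\ref{exact}).
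\end{proof}

Choose $\sigma\in\Omega^2(M)$ with $d\sigma=p^*\mathrm{vol}$. Then $\sigma$ is closed on the leaves. Its periods on them are locally constant, because $\mathrm{vol}$ pulls back to zero along any curve. For small $\theta\in\R$, adding $\theta\sigma$ to the symplectic forms of the leaves gives a Poisson structure $\pi_\theta$ with the same leaves and the same monodromy groups. By (M2), every $(M,\pi_\theta)$ is of strong compact type. We show that only countably many of them have a compact realization of dimension $\dim M+3$.

Let $(S,\omega)$ be such a realization, which we may take connected. The space of components of its fibers is a finite covering $M'$ of $M$. As the leaves are simply connected, $M'$ is pulled back from a finite covering $B'$ of $\R^3/\Z^3$.

The Hamiltonian vector fields of $db_1,db_2,db_3$ commute and span the tangent spaces to the fibers of $S\rmap M'$. By the action-angle theorem \cite{DD}, their periods form a smooth bundle of lattices, which contains the monodromy lattice. It is therefore constant and rational. Thus $S\rmap M'$ is a principal torus bundle.

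Choose a connection $(A_1,A_2,A_3)$ dual to these vector fields, with curvature forms $R_i\in\Omega^2(M')$. The classes $[R_i]$ are rational. The form $\omega-\sum A_i\wedge db_i$ descends to a $2$-form $\widetilde\omega_\theta$ on $M'$. It extends the leafwise symplectic form of $\pi_\theta$, and
\[ d\widetilde\omega_\theta=-\sum_i R_i\wedge db_i .\]

There are only countably many possibilities for $M'$ and the classes $[R_i]$. Suppose that two values $\theta\neq\theta'$ give the same ones. After changing one of the connections, we may assume that the curvature forms agree. Then
\[ \sigma'=\sigma-\frac{\widetilde\omega_\theta-\widetilde\omega_{\theta'}}{\theta-\theta'} \]
restricts to zero on the leaves of $M'$, and $d\sigma'$ is the pull-back of $\mathrm{vol}$. In the de Rham spectral sequence of $M'\rmap B'$, the form $\sigma'$ thus defines an element of $E_2^{1,1}$ which $d_2$ sends to the non-zero class $[\mathrm{vol}]\in E_2^{3,0}=H^3(B')$. But $E_2^{1,1}=0$, since the fibers are simply connected. This contradiction proves Theorem \ref{nominimal}.

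\section{Some remarks}

When $B$ is a manifold, the leaves in Theorem \ref{main} are explicit. The substitution $y\mapsto y-\beta_b(x,\cdot)$ shows that the leaf over $b$ is the resolution of the quotient by $\pm1$ of the symplectic torus
\[ \big(V/L\times V^*/L^*,\ \omega_{\mathrm{can}}+2\beta_b\big).\]
If the holonomy has rational translation parts, $H$ can be taken of rank $q+1$, and the leaves have dimension $2q+4$. Note also that $P/\Gamma\rmap B$ is a compact symplectic realization of the zero Poisson structure whose fibers are simply connected. This contrasts with Lagrangian fibrations, whose fibers are tori.

The condition in Theorem \ref{sproper} is not automatic. Take a meromorphic $1$-form on $\mathbb C$ with infinitely many rationally independent residues. Its real and imaginary parts define an integral affine structure on the complement of its zeros and poles. Any group $H$ as in (\ref{H}) contains, as constants, all the integrals of these two forms over loops. So it is not finitely generated.

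Theorem \ref{main} also shows that strong compactness puts no restriction on the affine geometry of the leaf space. For instance, the leaf spaces of all Poisson manifolds of strong compact type are complete if and only if the Markus conjecture holds for compact integral affine manifolds.

Finally, the leaf space is not the only Morita invariant. In \cite{PMCT2} the groupoid is described as a symplectic gerbe over $B$, whose class is the obstruction for it to come from a proper realization of minimal dimension. This class vanishes for the examples of Theorem \ref{main}, and it does not vanish for those of Theorem \ref{nominimal}. We have not determined which classes occur over a given $B$.

\end{document}
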